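\documentclass[11pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\ma}{\mathcal{A}}
\newcommand{\mb}{\mathcal{B}}
\newcommand{\mg}{\mathcal{G}}
\newcommand{\mj}{\mathcal{J}}
\newcommand{\mq}{\mathcal{P}}
\newcommand{\mw}{\mathcal{W}}
\newcommand{\mz}{\mathcal{Z}}
\newcommand{\ot}{\otimes}
\newcommand{\ex}{{\textstyle\bigwedge}}
\DeclareMathOperator{\cliff}{Cliff}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sing}{Sing}

\begin{document}
\title{Green's conjecture in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Canonical curve, syzygy, Clifford index, rational normal scroll, principal submatrix}
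\subjclass[2020]{14H51, 13D02, 14N05}

\begin{abstract}
Fix an integer $p\ge 0$. We prove that Green's conjecture on the $p$th syzygies holds for every smooth complex canonical curve of genus greater than $5(p+3)^7$. More generally, if $r\ge 5(k+2)^7$, then a normal and linearly normal variety in $\pp^r$ has a linear strand of length at least $r-k$ exactly when it lies on a rational normal scroll of dimension $k$. The proof reads a syzygy through a bounded number of principal submatrices of bounded order.
\end{abstract}
\maketitle

Let $X\subset \pp^r$ be a complex projective variety, always assumed irreducible and not contained in a hyperplane. Let $V$ be the space of linear forms, and $I_X$ the ideal of $X$ in $R=\sym V$. The syzygies of $X$ are recorded by the spaces
\[
K_{p,q}(X) := \mathrm{Tor}^R_p(R/I_X,\cc)_{p+q}.
\]

For a smooth curve $C$ of genus $g\ge 4$, the Clifford index $\cliff(C)$ is the minimum of $\deg A-2h^0(A)+2$ over all line bundles $A$ with $h^0(A)\ge 2$ and $h^1(A)\ge 2$. Suppose that $C$ is not hyperelliptic, and embed it canonically in $\pp^{g-1}$. Green \cite{green84} conjectured that for $0\le p\le g-3$, the space $K_{p,2}(C)$ vanishes if and only if $p<\cliff(C)$. Our first result proves this for {\it every} curve whose genus is large compared with $p$.

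\begin{thm}\label{mainthm}
Let $p\ge 0$, and let $C$ be a smooth canonical curve of genus $g>5(p+3)^7$. Then
\[
K_{p,2}(C)=0 \iff p<\cliff(C).
\]
In particular, Green's conjecture holds in full for every canonical curve with $g>5(\cliff(C)+2)^7$, and every curve with $\cliff(C)\ge 3(p+3)^7$ has $K_{p,2}(C)=0$.
\end{thm}

This is a special case of a statement about varieties of any dimension. A rational normal scroll of dimension $k$ in $\pp^r$ is the variety defined by the $2\times2$ minors of a $2\times(r-k+1)$ matrix of linear forms in which no invertible row and column operations can produce a zero entry. Cones are allowed.

\begin{thm}\label{scrollthm}
Let $k\ge 1$ and $r\ge 5(k+2)^7$. Let $X\subset\pp^r$ be a normal variety with $H^0(\oo_X(1))=V$. Then $K_{r-k,1}(X)\ne 0$ if and only if $X$ lies on a rational normal scroll of dimension $k$.
\end{thm}

\noindent {\it Remarks.} (i) The nonvanishing of $K_{p,2}(C)$ for $\cliff(C)\le p\le g-3$ is due to Green and Lazarsfeld \cite[Appendix]{green84}. For arbitrary curves, the vanishing was known for $p=0$ (Noether), $p=1$ (Petri) and $p=2$ (Voisin \cite{voisin88}, Schreyer \cite{schreyer91}). To our knowledge, for no $p\ge3$ was any lower bound on the Clifford index known to force $K_{p,2}(C)=0$. The conjecture has been proved for general curves by Voisin \cite{voisin02, voisin05} (see also \cite{afprw}), for general curves of given gonality and curves satisfying a Brill--Noether growth condition \cite{schreyer89, aprodu05}, and for curves on K3 surfaces \cite{aprodufarkas}. A recent survey is \cite{farkas26}. Theorem \ref{mainthm} has no hypothesis of this kind. It does not settle the whole conjecture: for each $p\ge 3$ it leaves out finitely many genera.

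(ii) For curves, the cases $k\le 2$ of Theorem \ref{scrollthm} are contained in Green's $K_{p,1}$ theorem \cite{green84}, and the case $k=3$ was studied by Ehbauer \cite{ehbauer}. For a fixed curve embedded in large degree, Theorem \ref{scrollthm} becomes the gonality theorem of Ein and Lazarsfeld \cite{el15}, made effective in \cite{rathmann, niupark}. Those results concern nonspecial embeddings. Our bound on $r$ depends on $k$ alone, which is why it applies to the canonical embedding.

(iii) One step of the proof resembles an idea of Chatterjee and Ledoux \cite{cl}. They show that the principal submatrices of a given order of a Hermitian matrix nearly all look alike, with bounds independent of the size of the matrix. The reason is that one index controls only one row and one column, that is, a term of rank at most two. Something similar holds for the symmetric matrices of the quadrics in a syzygy. In coordinates given by general points, each of these is supported on a principal submatrix of order $k+2$, and they all look alike. The rank two term belonging to an index lets us eliminate the corresponding variable, and so boundedly many submatrices control the geometry, however large $r$ is. General position takes the place of the concentration inequality of \cite{cl}, which we do not use.

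(iv) Coordinates given by general points go back to Petri. The zero set of a syzygy and its projections from points appear in \cite{green84, ehbauer, aprodu02}. The second half of our proof uses symmetric products in the manner of \cite{voisin02, el15}, and the induction in Lemma \ref{surj} is related to the treatment of finite sets of points in \cite{gl88}.
\vskip.1in

{\it An example.} Some lower bound on $r$ is needed in Theorem \ref{scrollthm}. Take a smooth plane curve $C$ of degree $k+3\ge5$ in its canonical embedding, so that $r=g-1=k(k+3)/2$. Its Clifford index is $k-1$, and hence $K_{r-k,1}(C)\cong K_{k-1,2}(C)^*\ne 0$. A rational normal scroll of dimension $k$ containing $C$ would give a pencil $A$ with $h^1(A)\ge g-k$. But the gonality of $C$ is $k+2$, so $\deg A\ge k+2$ and any $k+1$ points impose independent conditions on canonical forms. This forces $h^1(A)\le g-k-1$. Thus the exponent $7$ in Theorem \ref{scrollthm} cannot be lowered below $2$. We have not tried to optimize it.
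\vskip.1in

{\it Ruled varieties.} Two classical results will be used to recognize varieties swept out by linear spaces.

\begin{thm}[Hartshorne \cite{hartshorne69}, Theorem 4.1]\label{hart}
Let $\Gamma$ be a smooth irreducible curve of genus $h$ on a smooth projective surface, with $\Gamma^2>4h+5$. Then there is a birational map from the surface to a $\pp^1$-bundle over $\Gamma$ which is an isomorphism near $\Gamma$ and takes $\Gamma$ to a section.
\end{thm}

\begin{thm}[B. Segre \cite{segre}; see also \cite{rogora}]\label{segre}
Suppose that the lines on a projective variety of dimension $n\ge2$ form a family of dimension at least $2n-3$. Then the variety is a linear space, a quadric, or the union of a one-parameter family of linear spaces of dimension $n-1$.
\end{thm}
\vskip.1in

{\it Syzygies and symmetric products.} For $P\ge2$ we have the standard description
\begin{equation}\label{strand}
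K_{P,1}(X)=\ker\bigl(\ex^{P-1}V\ot (I_X)_2\to \ex^{P-2}V\ot \sym^3V\bigr),
\end{equation}
where the map is the Koszul differential. An element $\gamma$ of this space is a linear map from $\ex^{P-1}V^*$ to $(I_X)_2$. We call the elements of its image the {\it quadrics of $\gamma$}. If they all vanish on another variety $Y$, then $\gamma\in K_{P,1}(Y)$.

Let $B$ be a smooth projective curve with canonical bundle $\omega$. For a globally generated vector bundle $E$ on $B$, put
\[
M_E=\ker(H^0(E)\ot\oo_B\to E),\qquad Q_E=M_E^*.
\]
Let $Y_E$ be the image of $\pp(E)$ in the projective space whose linear forms are $V=H^0(E)$. The quadrics containing $Y_E$ form the kernel of $\sym^2V\to H^0(\sym^2E)$. So $K_{P,1}(Y_E)$ is the middle homology of the global sections of the last three terms of the exact sequence
\[
0\to\ex^{P+1}M_E\to\ex^{P+1}V\ot\oo_B\to\ex^PV\ot E\to\ex^{P-1}V\ot\sym^2E.
\]
It is therefore the kernel of $H^1(\ex^{P+1}M_E)\to\ex^{P+1}V\ot H^1(\oo_B)$. By Serre duality,
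\begin{equation}\label{dual}
K_{P,1}(Y_E)^*=\mathrm{coker}\bigl(\ex^{P+1}V^*\ot H^0(\omega)\to H^0(\ex^{P+1}Q_E\ot\omega)\bigr).
\end{equation}

Let $B_j$ be the $j$th symmetric product of $B$. For a vector bundle $\mg$ on $B$, let $\mg^{[j]}$ be the bundle on $B_j$ with fibre $H^0(\mg|_\xi)$ at $\xi$. For a globally generated line bundle $L$, put $N_L=\det L^{[j]}$. Then
\begin{equation}\label{voisin}
H^0(N_L)=\ex^jH^0(L),\qquad H^0(\mg^{[j]}\ot N_L)=H^0(\mg\ot\ex^{j-1}M_L\ot L),
\end{equation}
and the evaluation map $H^0(\mg)\ot N_L\to\mg^{[j]}\ot N_L$ induces the Koszul map on global sections. This is Voisin's description of syzygies \cite{voisin02}, in the form used in \cite[Section 1]{el15}. It holds for $\mg$ of any rank by the projection formula, because the pullback of $N_L$ to $B\times B_{j-1}$ has direct image $\ex^{j-1}M_L\ot L$ on $B$. The pullback of $N_L$ to the Cartesian product $B^j$ is $L^{\boxtimes j}(-\sum_{s<t}\Delta_{st})$, where the $\Delta_{st}$ are the diagonals.
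\vskip.1in

{\it Principal submatrices.} The main step is to show that a long syzygy fibres $X$ over a curve of small genus.

\begin{prop}\label{fibration}
Let $k\ge1$ and $r\ge 4(k+1)^4+k+5$. Let $X\subset\pp^r$ be a variety and $\gamma$ a nonzero element of $K_{r-k,1}(X)$. Then there is a dominant rational map from $X$ to a smooth curve $B$ of genus at most $(k+1)^4$, whose general fibre lies in a linear space of dimension at most $k-1$ on which all the quadrics of $\gamma$ vanish.
\end{prop}

\begin{proof}
Let $Z$ be the common zero set of the quadrics of $\gamma$, and let $Y^0$ be an irreducible component of $Z$ containing $X$. As long as $X\subset\sing Y^i$, let $Y^{i+1}$ be an irreducible component of $\sing Y^i$ containing $X$. This process ends with a variety $Y$ such that $X\subset Y\subset Z$ and $X\not\subset\sing Y$. Let $n=\dim Y\ge1$, and let $h$ be the geometric genus of a general curve section of $Y$. We will show that $n\le k$ and $h\le(k+1)^4$.

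Take general points $x_0,\ldots,x_r$ of $Y$, and coordinates $z_0,\ldots,z_r$ in which they are the coordinate points. By \eqref{strand}, we can write
\[
\gamma=\sum_{|I|=k+2}\Bigl(\bigwedge_{a\notin I}z_a\Bigr)\ot q_I,
\]
where $I$ runs over subsets of $\{0,\ldots,r\}$, and the quadrics $q_I$ satisfy
\begin{equation}\label{cocycle}
\sum_{i\in J}\pm z_i\,q_{J\setminus\{i\}}=0\qquad\text{whenever } |J|=k+3.
\end{equation}
No $q_I$ contains the square of a variable, since $q_I$ vanishes at the coordinate points. Now take $a\notin I$ and $J=I\cup\{a\}$. The terms of \eqref{cocycle} divisible by $z_a^2$ add up to $\pm z_a^2\,\partial q_I/\partial z_a$. Hence $q_I$ does not involve $z_a$. In other words, the matrix of $q_I$ is supported on the principal submatrix indexed by $I$.

All off-diagonal entries of all these submatrices are nonzero. Indeed, up to a nonzero factor, the coefficient of $z_iz_j$ in $q_I$ is the value of the multilinear form $\gamma$ at vectors representing $(x_a)_{a\notin I}$, $x_i$ and $x_j$. These are independently chosen general points of $Y$. Since $Y$ spans $\pp^r$ and $\gamma\ne0$, the value is nonzero.

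For $a>k$, separate the row and column with index $a$ to write
\[
q_{\{0,\ldots,k,a\}}=z_a\ell_a-f_a,
\]
where $\ell_a\ne0$ is linear and $f_a$ is quadratic in $z_0,\ldots,z_k$. Let $\varphi:\pp^r\dashrightarrow\pp^k$ be the projection to the coordinates $z_0,\ldots,z_k$. Let $\Omega\subset\pp^k$ and $Z^\circ\subset Z$ be the open sets where no $\ell_a$ vanishes. On $Z^\circ$ we have $z_a=f_a/\ell_a$. Therefore $\varphi$ maps $Z^\circ$ isomorphically onto the closed subset of $\Omega$ defined by the vanishing of all the expressions
\[
\psi_I:=q_I(z_0,\ldots,z_k,f_{k+1}/\ell_{k+1},\ldots,f_r/\ell_r).
\]
Each $\psi_I$ is determined by at most $k+3$ of the quadrics, and so by at most $(k+3)\binom{k+2}{2}$ complex numbers.

Every $Y^i$ spans $\pp^r$, and so meets $Z^\circ$. Let $Y^i_0$ be the closure of $\varphi(Y^i\cap Z^\circ)$ in $\pp^k$, and define $Y_0$ likewise. Then $Y$ is birational to $Y_0$, which shows that $n\le k$.

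We now reach $Y^0_0$ by a chain of irreducible varieties containing it, starting from $T_0=\pp^k$. Suppose that $T_i\ne Y^0_0$. Since $Y_0^0\cap\Omega$ is an irreducible component of the zero set of the $\psi_I$, some $\psi_I$ does not vanish identically on $T_i\cap\Omega$. Let $T_{i+1}$ be an irreducible component containing $Y_0^0$ of the closure of $T_i\cap\Omega\cap\{\psi_I=0\}$. The dimension drops at each step, so we arrive at $Y_0^0$ after at most $k-1$ steps. Thus $Y_0^0$ is defined over an algebraically closed subfield $\Phi$ of $\cc$ with
\begin{equation}\label{trdeg}
\mathrm{trdeg}(\Phi/\mathbb{Q})\le(k-1)(k+3)\binom{k+2}{2}.
\end{equation}
Each $Y_0^{i+1}$ is an irreducible component of $\sing Y_0^i$. So $Y_0$ is also defined over~$\Phi$.

Next we compare \eqref{trdeg} with the number of parameters in the choice of the points. Fix a countable algebraically closed field $\Bbbk\subset\cc$ over which $\gamma$ and $Y$ are defined. Consider the tuples $(x_0,\ldots,x_r,\Pi)$ in which the $x_i$ are linearly independent points of $Y$, and $\Pi$ is a linear space of codimension $n-1$ containing $x_{k+1},\ldots,x_r$. They form a Grassmann bundle over an open subset of $Y^{r+1}$, which is irreducible. Choose a tuple that is generic over $\Bbbk$, and apply the above to its points.

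A general linear space of codimension $n-1$ meets $Y$ in an irreducible curve that spans it, and so it occurs in some tuple. Hence $\Pi$ is itself generic, and $\Gamma=Y\cap\Pi$ is an irreducible curve of geometric genus $h$. Moreover, $(x_{k+1},\ldots,x_r)$ is a generic point of $\Gamma^{r-k}$ over the algebraic closure $\Bbbk_1$ of $\Bbbk(\Pi)$. On the other hand, once the $x_i$ are given, $\Pi_0=\varphi(\Pi)$ is a generic linear space of codimension $n-1$ in $\pp^k$. So $\Gamma_0=Y_0\cap\Pi_0$ is an irreducible curve meeting $\Omega$, and $\varphi$ maps $\Gamma$ birationally onto $\Gamma_0$. The choice of $\Pi_0$ involves at most $k^2$ parameters. By \eqref{trdeg}, the curve $\Gamma_0\subset\pp^k$ is therefore defined over a field $\Phi'$ of transcendence degree at most $(k+1)^4$.

Suppose that $h\ge2$. Then $\Gamma_0$ is not a line, so $\dim\Pi\ge r-k+2$. By the general position theorem \cite[Chapter III]{acgh}, the span of $x_{k+1},\ldots,x_r$ meets $\Gamma$, as a scheme, exactly in $D=x_{k+1}+\cdots+x_r$. Thus on the normalization $\tilde\Gamma$ we have
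\[
\varphi^*\oo_{\pp^k}(1)=\oo_{\tilde\Gamma}(1)(-D).
\]
Since $h\ge 2$, there are only finitely many birational morphisms $\tilde\Gamma\to\Gamma_0$. So all of them are defined over the algebraic closure $\Psi$ of $\Bbbk_1\Phi'$, and the class of $D$ in $\mathrm{Pic}(\tilde\Gamma)$ is a $\Psi$-point. But this class is a generic point, over $\Bbbk_1$, of the variety of effective classes of degree $r-k$, which has dimension $\min\{h,r-k\}$. It follows that
\[
\min\{h,r-k\}\le\mathrm{trdeg}(\Psi/\Bbbk_1)\le(k+1)^4.
\]
As $r-k>(k+1)^4$, we get $h\le(k+1)^4$. This also holds, trivially, if $h\le1$.

If $n=1$, then $X=Y$ and we take $B$ to be its normalization. So let $n\ge2$. We have
\[
\deg Y\ge r-n+1\ge r-k+1>4h+5.
\]
Apply Theorem \ref{hart} to a general hyperplane section on a resolution of a general surface section of $Y$. The fibres of the $\pp^1$-bundle have degree one, so the surface section is covered by lines. Containing a given line imposes $2(n-2)$ conditions on a linear space of codimension $n-2$. Hence the lines on $Y$ form a family of dimension at least $2n-3$. Since $\deg Y>2$, Theorem \ref{segre} shows that $Y$ is the union of a family of linear spaces of dimension $n-1$, which we call rulings, parametrized by an irreducible curve in the Grassmannian.

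Let $B$ be the normalization of this curve, and $Y'\subset B\times\pp^r$ the total space of the family. The map $Y'\to Y$ is birational. Otherwise a general surface section would have two lines through its general point, and would be a plane or a quadric. A general curve section of $Y$ meets a general ruling in one point, so $B$ has genus $h$.

By Zariski's main theorem, the fibre of $Y'\to Y$ over a smooth point of $Y$ is connected. It is therefore a single point or all of $B$. The points lying on every ruling form a proper linear subspace, which cannot contain $X$. Since also $X\not\subset\sing Y$, the map $Y'\to Y$ is an isomorphism over a general point of $X$. This gives a rational map $X\dashrightarrow B$ whose fibres lie in rulings. It is dominant because $X$ spans $\pp^r$. The rulings lie in $Z$ and have dimension at most $k-1$, as required.
\end{proof}
\vskip.1in

{\it Vector bundles on curves.} It remains to understand long syzygies of the varieties $Y_E$. Fix $k\ge1$ and a smooth projective curve $B$ of genus $h$, and put
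\[
\sigma:=5k(h+k).
\]

\begin{lmm}\label{surj}
Let $G$ be a globally generated vector bundle on $B$, possibly zero, with $\deg G\le(k-1)(4h+k)$. Put $U=H^0(G)$ and $u=\dim U$. Suppose that
\begin{equation}\label{hyp}
\rank\bigl(U\to H^0(G|_\xi)\bigr)\ge k+1-\deg\xi
\end{equation}
for every effective divisor $\xi$ with $\deg\xi\le k$ and $h^0(\xi)\ge2$. Let $L$ be a line bundle of degree at least $(k^2+2k+3)\sigma$. Then for $1\le j\le k$, the natural map
\[
\ex^{u-k+j}U^*\ot H^0(\omega)\ot\ex^jH^0(L)\to H^0\bigl(\ex^{u-k+j}Q_G\ot\omega\ot\ex^{j-1}M_L\ot L\bigr)
\]
is surjective.
\end{lmm}

\begin{proof}
We work on $T=B^j$. Let $F_s$ be a fibre of the $s$th projection, and $H=F_1+\cdots+F_j$. For a vector bundle $\ma$ on $T$, write $\ma\succeq c$ if $\ma$ has a filtration whose quotients are line bundles $\mathcal{L}$ with $\mathcal{L}-cH$ nef. These bounds add under tensor products, and $\ma\succeq c$ implies $\ex^q\ma\succeq qc$. Since $K_T\equiv(2h-2)H$, the Kodaira vanishing theorem gives
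\begin{equation}\label{kodaira}
H^q(\ma)=0\qquad\text{if } q>0\text{ and }\ma\succeq\sigma.
\end{equation}
The divisors $(h+1)(F_s+F_t)\pm\Delta_{st}$ are nef. With the plus sign, this is seen on $B\times B$ by intersecting with the diagonal. With the minus sign, the divisor is numerically the pullback of the theta divisor by the sum map $B\times B\to\mathrm{Pic}^2(B)$.

For $(y_1,\ldots,y_j)\in T$ and $S\subset\{1,\ldots,j\}$, put $\xi_S=\sum_{s\in S}y_s$. Given a vector bundle $\mg$ on $B$ and a set $S'$ disjoint from $S$, let $\mg_{S,S'}$ be the bundle on $T$ with fibres $H^0(\mg(-\xi_{S'})|_{\xi_S})$, and let $\mg_S=\mg_{S,\emptyset}$. Removing one point of $S$ at a time filters $\mg_{S,S'}$ by bundles of the form $\mathrm{pr}_s^*\mg(-\sum_t\Delta_{st})$, with fewer than $k$ terms in the sum.

Call $\mg$ {\it tame} if it is filtered by line bundles of degree at least $-\deg G-2h-2$. Since $\deg G+2h+2+k(h+1)\le\sigma$, we have
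\begin{equation}\label{tame}
\mg_{S,S'}\succeq-\sigma\ \text{ if $\mg$ is tame},\qquad (\mg_S)^*\succeq-\sigma\ \text{ if $\mg^*$ is tame}.
\end{equation}
Put $\mq^e=\ex^eQ_G\ot\omega$. A nonzero globally generated bundle on a curve is an extension of its determinant by a trivial bundle. Applying this to $G$ and $Q_G$, we see that $\omega$, $\omega^*$, $G^*$, $\mq^e$ and $G^*\ot\mq^e$ are tame. So is the kernel of $\ex^eU^*\ot\omega\to\mq^e$, which is filtered by the bundles $\ex^aG^*\ot\mq^{e-a}$ with $a\ge1$.

We claim that if $|S|=m$, $e=u-k+m$ and $\ma\succeq(k^2+k+2+m)\sigma$, then the evaluation map
\begin{equation}\label{claim}
\ex^eU^*\ot H^0(\omega)\ot H^0(\ma)\to H^0(\mq^e_S\ot\ma)
\end{equation}
is surjective. This implies the lemma. Indeed, take $m=j$ and let $\ma$ be the pullback of $N_L$, so that $\ma\succeq\deg L-\sigma$. Then pass to invariants of the symmetric group and use \eqref{voisin}.

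The claim is proved by induction on $m$. It is trivial if $m=0$ or $e<0$. Otherwise we may assume that $S=\{1,\ldots,m\}$. Write $\xi=\xi_S$, and let $\mathfrak{I}$ be the image of \eqref{claim}. Put $\mw=(G_S)^*$. The dual of evaluation is a map $\mw\to U^*\ot\oo_T$, and exterior multiplication gives
\[
\mu:\mw\ot\mq^{e-1}_S\to\mq^e_S.
\]
We first show that
\begin{equation}\label{wedge}
\mu\bigl(H^0(\mw\ot\mq_S^{e-1}\ot\ma)\bigr)\subset\mathfrak{I}.
\end{equation}

Let $\eta_s=y_1+\cdots+y_s$, and let $\mw_s=(G_{\{1,\ldots,s\}})^*$. These bundles form a filtration $0=\mw_0\subset\cdots\subset\mw_m=\mw$. The fibre of $\mw_s\ot\mq_S^{e-1}$ is $\Hom_\cc(G|_{\eta_s},\mq^{e-1}|_\xi)$. Let $\mz_s$ be the subbundle of $\oo_B$-linear maps. Such a map takes values in the submodule $\mq^{e-1}(\eta_s-\xi)|_{\eta_s}$, so
\[
\mz_s=(G^*\ot\mq^{e-1})_{\{1,\ldots,s\},\{s+1,\ldots,m\}}\succeq-\sigma.
\]
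On $\mz_s$, the map $\mu$ is induced by the product $G^*\ot\ex^{e-1}Q_G\to\ex^eQ_G$. This product is zero because $Q_G=(U^*\ot\oo_B)/G^*$. Thus $\mu(\mz_s)=0$.

Let $\mj_s$ be the kernel of the restriction $\mq^{e-1}_S\to\mq^{e-1}_{S\setminus\{s\}}$. Its fibre is $\mq^{e-1}(y_s-\xi)|_{y_s}$. Passing from $\mw_s$ to $\mw_s/\mw_{s-1}$ amounts to restricting a map to the submodule $G(-\eta_{s-1})|_{y_s}$ of $G|_{\eta_s}$, and an $\oo_B$-linear map sends this submodule into $\mj_s$. We obtain an exact sequence
\begin{equation}\label{zseq}
0\to\mz_{s-1}\to\mz_s\to(\mw_s/\mw_{s-1})\ot\mj_s\to0,
\end{equation}
since the last map is just the restriction of $G^*\ot\mq^{e-1}(\eta_s-\xi)$ from $\eta_s$ to $y_s$.

Now let $\alpha$ be a section of $\mw_s\ot\mq_S^{e-1}\ot\ma$. We prove that $\mu(\alpha)\in\mathfrak{I}$ by induction on $s$, the case $s=0$ being trivial. By \eqref{tame}, the claim for $S\setminus\{s\}$ applies to the bundle $\mw_s\ot\ma$. So there is an element of
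\[
\ex^{e-1}U^*\ot H^0(\omega)\ot H^0(\mw_s\ot\ma)
\]
whose evaluation $\beta\in H^0(\mw_s\ot\mq_S^{e-1}\ot\ma)$ agrees with $\alpha$ on $\xi-y_s$. Applying $H^0(\mw_s\ot\ma)\to U^*\ot H^0(\ma)$ and exterior multiplication to this element shows that $\mu(\beta)\in\mathfrak{I}$. The difference $\alpha-\beta$ is a section of $\mw_s\ot\mj_s\ot\ma$. By \eqref{zseq} and \eqref{kodaira}, its image in $(\mw_s/\mw_{s-1})\ot\mj_s\ot\ma$ lifts to a section $\zeta$ of $\mz_s\ot\ma$. Then $\mu(\zeta)=0$, and $\alpha-\beta-\zeta$ is a section of $\mw_{s-1}\ot\mq^{e-1}_S\ot\ma$. This proves \eqref{wedge}.

Next we use the hypothesis. Put $m'=k+1-m$, and let
\[
\mb_1=\ex^mH^0(\omega)\ot\ex^m(\omega_S)^*,\qquad \mb_2=\ex^{m'}U\ot\ex^{m'}\mw.
\]
The minors of $H^0(\omega)\ot\oo_T\to\omega_S$ and of $U\ot\oo_T\to G_S$ give maps $\mb_1\to\oo_T$ and $\mb_2\to\oo_T$. The first is surjective where $h^0(\xi)=1$, by Riemann--Roch. The second is surjective where $h^0(\xi)\ge2$, by \eqref{hyp}. So $\mb=\mb_1\oplus\mb_2$ surjects onto $\oo_T$, and its Koszul complex is exact. We have $\mb\succeq-k\sigma$, and hence $\ex^{q+1}\mb\ot\omega_S\ot\ma\succeq\sigma$ for $1\le q\le k$. Since $\dim T\le k$, it follows from \eqref{kodaira} that the first of the maps
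\[
\ex^eU^*\ot H^0(\mb\ot\omega_S\ot\ma)\to\ex^eU^*\ot H^0(\omega_S\ot\ma)\to H^0(\mq^e_S\ot\ma)
\]
is surjective. So is the second, because the kernel of $\ex^eU^*\ot\omega\to\mq^e$ is tame. It remains to check that the contributions of $\mb_1$ and $\mb_2$ both lie in $\mathfrak{I}$.

By Cramer's rule, the map $\mb_1\ot\omega_S\to\omega_S$ factors through $H^0(\omega)\ot\oo_T$. This takes care of $\mb_1$.

For $\mb_2$, let $v\in\ex^{m'}U$, let $\tau\in\ex^eU^*$, and let $w$ be a local section of $\ex^{m'}\mw$. Elements of $U$ act by contraction on the algebra $\ex(\mw\oplus U^*)=\ex\mw\ot\ex U^*$, compatibly with its natural map to $\ex U^*\ot\oo_T$. The image of $w\ot\tau$ under that map is zero, since $m'+e=u+1$. So the image of its contraction by $v$ is zero too. By the Leibniz rule, this contraction is
\[
\pm\langle v,w\rangle\ot\tau+\rho(v,w,\tau),\qquad \rho(v,w,\tau)\in\bigoplus_{a\ge1}\ex^a\mw\ot\ex^{e-a}U^*,
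\]
where $\rho$ is $\oo_T$-linear in each argument. For $a\ge1$, $\ex^a\mw$ is a direct summand of $\mw\ot\ex^{a-1}\mw$. Hence the map $\mb_2\ot\ex^eU^*\to\ex^eU^*\ot\oo_T$ factors through the product map from $\mw\ot\ex^{e-1}U^*$. By \eqref{wedge}, the contribution of $\mb_2$ lies in $\mathfrak{I}$. This proves the claim.
\end{proof}

\begin{prop}\label{pencil}
Let $E$ be a globally generated vector bundle of rank at most $k$ on $B$, with $h^0(E)=r+1$ and $r\ge(k+2)^2\sigma$. If $K_{r-k,1}(Y_E)\ne0$, then there is an effective divisor $\xi$ on $B$ such that
\[
h^0(\xi)\ge2\qquad\text{and}\qquad h^0(E(-\xi))\ge r+1-k.
\]
\end{prop}

\begin{proof}
We first reduce to a direct sum. Since $E$ is globally generated, $\deg E\ge r+1-k$. Let $E_1\subset E$ be the part of the Harder--Narasimhan filtration with slopes at least $4h+k$. It is nonzero because $\deg E>k(4h+k)$. Take a line bundle $N$ of degree $2h+k$. All slopes of $E_1\ot N^{-1}$ are at least $2h$, so this bundle is globally generated. General sections of it give an exact sequence
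\[
0\to N^{\oplus(\rank E_1-1)}\to E_1\to L\to0
\]
with $L$ a line bundle. Put
\[
G=N^{\oplus(\rank E_1-1)}\oplus(E/E_1),\qquad E_0=G\oplus L.
\]
Then $G$ is globally generated, $\deg G\le(k-1)(4h+k)$, and
\[
\deg L=\deg E-\deg G\ge r-\sigma\ge(k^2+2k+3)\sigma.
\]
If $\xi$ is an effective divisor of degree at most $k$, possibly zero, then $N(-\xi)$ and $L(-\xi)$ have no $H^1$. Therefore
\begin{equation}\label{same}
h^0(E(-\xi))=h^0(E_0(-\xi)).
\end{equation}

The bundle $E_0$ is the associated graded of a filtration of $E$. By \eqref{same} with $\xi=0$, the induced filtration of $H^0(E)$ has associated graded $H^0(E_0)$. The leading term of a quadric containing $Y_E$ is a quadric containing $Y_{E_0}$, because $\sym^2E_0$ is the associated graded of $\sym^2E$. So by \eqref{strand}, the leading term of a nonzero element of $K_{r-k,1}(Y_E)$ is a nonzero element of $K_{r-k,1}(Y_{E_0})$.

Now suppose that the required divisor does not exist. Let $U=H^0(G)$, $u=\dim U$ and $l=h^0(L)$. If $\deg\xi\le k$ and $h^0(\xi)\ge2$, then \eqref{same} gives
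\[
\deg\xi+\rank\bigl(U\to H^0(G|_\xi)\bigr)=r+1-h^0(E(-\xi))\ge k+1.
\]
Thus \eqref{hyp} holds. Consider the map in \eqref{dual} for $E_0$ and $P=r-k$. We have $Q_{E_0}=Q_G\oplus Q_L$ and $P+1=u+l-k$. So this map is the direct sum, over all integers $j$, of the maps
\[
\ex^{u-k+j}U^*\ot\ex^{l-j}H^0(L)^*\ot H^0(\omega)\to H^0\bigl(\ex^{u-k+j}Q_G\ot\ex^{l-j}Q_L\ot\omega\bigr).
\]
The target is zero unless $1\le j\le k$. For such $j$, we have $\ex^{l-j}H^0(L)^*\cong\ex^jH^0(L)$ and $\ex^{l-j}Q_L\cong\ex^{j-1}M_L\ot L$, and the map is that of Lemma \ref{surj}. Hence all these maps are surjective, and $K_{r-k,1}(Y_{E_0})=0$. This is a contradiction.
\end{proof}
\vskip.1in

The two theorems now follow quickly.

\begin{proof}[Proof of Theorem \ref{scrollthm}]
A rational normal scroll of dimension $k$ is resolved by an Eagon--Northcott complex of length $r-k$, so it has $K_{r-k,1}\ne0$ (see \cite{eisenbud}). If it contains $X$, then $K_{r-k,1}(X)\ne0$ by \eqref{strand}.

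Conversely, let $\gamma$ be a nonzero element of $K_{r-k,1}(X)$. Take the rational map of Proposition \ref{fibration}, and resolve it to a morphism $\pi:\tilde X\to B$ with $\tilde X$ smooth. Since $X$ is normal, $H^0(\oo_{\tilde X}(1))=V$. Let $E$ be the image of $V\ot\oo_B$ in $\pi_*\oo_{\tilde X}(1)$. This is a globally generated vector bundle with $H^0(E)=V$.

For general $b\in B$, the space $\pp(E_b)\subset\pp^r$ is the span of the image of $\pi^{-1}(b)$. So $\rank E\le k$, and the quadrics of $\gamma$ vanish on $Y_E$. Hence $K_{r-k,1}(Y_E)\ne0$. The genus $h$ of $B$ is at most $(k+1)^4$, and so
\[
(k+2)^2\sigma=5k(k+2)^2(h+k)\le5(k+2)^7\le r.
\]
Let $\xi$ be the divisor given by Proposition \ref{pencil}. Choose linearly independent sections $t_0,t_1$ of $\oo_B(\xi)$ and $w_0,\ldots,w_{r-k}$ of $E(-\xi)$. The products $t_iw_j$ form a $2\times(r-k+1)$ matrix of linear forms whose minors vanish on $X$. A product of two nonzero sections is nonzero, so no row and column operations can produce a zero entry. The minors therefore define a rational normal scroll of dimension $k$ containing~$X$.
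\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
If $p\ge\cliff(C)$, then $K_{p,2}(C)\ne0$ by the theorem of Green and Lazarsfeld quoted in Remark (i). Conversely, suppose that $K_{p,2}(C)\ne0$. The canonical ring is Gorenstein, which gives $K_{p,2}(C)^*\cong K_{g-2-p,1}(C)$ (see \cite{green84, eisenbud}). Apply Theorem \ref{scrollthm} with $r=g-1$ and $k=p+1$. We get a $2\times(g-k)$ matrix of canonical forms which has rank one on $C$ and defines a scroll. The ratio of its two rows is a nonconstant rational function. Let $A$ be the line bundle of its divisor of poles. Then $h^0(A)\ge2$. The entries of the row in the denominator are linearly independent and vanish on that divisor, so $h^1(A)\ge g-k\ge2$. By Riemann--Roch,
\[
\cliff(C)\le g+1-h^0(A)-h^1(A)\le k-1=p.
\]
This proves the equivalence.

If $g>5(\cliff(C)+2)^7$, the equivalence applies to every $p<\cliff(C)$, and the other values of $p$ are covered by Green and Lazarsfeld. Finally, $g>2\cliff(C)$ for every curve. So $\cliff(C)\ge3(p+3)^7$ implies both $g>5(p+3)^7$ and $p<\cliff(C)$, and hence $K_{p,2}(C)=0$.
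\end{proof}

\end{document}
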